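\documentclass{revtex4-1}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\PSK}{P^{\mathrm{SK}}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Mean-field theory is exact for long-range Ising spin glass models at any temperature, ferromagnetic bias and field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mori conjectured that spin glasses with non-additive long-range interactions have the free energy of the Sherrington-Kirkpatrick (SK) model. Okuyama and Ohzeki proved this on the Nishimori line, and other results concern centered couplings. We prove the equivalence for Gaussian couplings with any non-negative mean, at any temperature, in any uniform field and in any dimension. The mean and the variance of the couplings are proportional to a symmetric doubly stochastic $N\times N$ matrix $K$, which need not be positive semidefinite. The only condition is $N^{-1}\Tr K^2\to0$, and it cannot be weakened. In a field, the local magnetization also takes its SK value. The main new ingredient is a two-point inequality for the Parisi equation. We also show that the equivalence can fail when the mean and the variance follow different matrices.
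\end{abstract}
\maketitle

\section{Introduction}

When each spin interacts weakly with very many others, the geometry of the interaction should become irrelevant. For ferromagnets with a Kac potential whose range is comparable to the system size, this was proved by Mori~\cite{Mori}. From a replica calculation, he conjectured that the corresponding spin glass has the free energy of the Sherrington-Kirkpatrick (SK) model.

Okuyama and Ohzeki~\cite{OO} proved the conjecture on the Nishimori line. For centered couplings, they extended the methods of Refs.~\cite{GT,FT} and obtained it at high temperature, or when all Fourier modes of the potential are non-negative. They identified the lack of a Gibbs-Bogoliubov inequality as the obstacle to going further.

Potentials with negative Fourier modes lead to non-convex multi-species models, whose theory has since advanced considerably. Bates and Sohn~\cite{BS} compared balanced models with a single-species model in one direction. Chen, Issa and Mourrat~\cite{CIM} proved equality in zero field. Boursier and Mourrat~\cite{BM} found a variational formula at fixed magnetizations for finitely many species; see also Refs.~\cite{CHI,CCM}. The limit of large coordination number is the subject of the recent Refs.~\cite{EA1,EA2}. We claim no priority for the case of centered couplings.

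Centered couplings and the Nishimori line are two curves in the plane of temperature and ferromagnetic bias. Elsewhere in this plane, the free energy is a maximum over magnetization profiles of a spin glass problem with site-dependent order parameters. The formula of Ref.~\cite{BM} does not say whether the uniform profile is the maximizer. To our knowledge, this question has been open for general potentials. Its answer does not follow formally from the centered case: we give an example in which the disorder alone and the ferromagnetic part alone both give the mean-field free energy, while their sum does not.

Here we prove the equivalence in the whole plane and in any uniform field, provided that the mean and the variance of the couplings have the same spatial profile, as they do on the Nishimori line. The result covers Kac potentials in the non-additive and van der Waals limits, power laws $r^{-\alpha}$ with $0\le\alpha\le d$, and the biased Edwards-Anderson model on any regular graphs of diverging degree. The reason is that a modulation of the magnetization forces a modulation of the overlap in the same direction. On each bond, at most one of the two can then be favorable, and we show that neither can pay for the single-site cost.

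Section II defines the model and recalls the solution of the SK model. Section III reduces a general interaction to a block model. Section IV gives a Gibbs-Bogoliubov inequality with replica symmetry breaking. The equivalence is proved in Sec.~V, and its limits are shown in Sec.~VI. Section VII concludes.

\section{Model}

A \emph{kernel} on $N$ sites is a symmetric $N\times N$ matrix $K$ with non-negative entries and unit row sums. For spins $\sigma_i=\pm1$, we consider
\begin{equation}
\mathcal H=-\sum_{i,j=1}^N\Big(\sqrt{K_{ij}/2}\;g_{ij}+\frac{J_0}{2}K_{ij}\Big)\sigma_i\sigma_j-h_0\sum_i\sigma_i ,
\end{equation}
where the $g_{ij}$ are independent standard Gaussian variables and $J_0\ge0$. We write $J=\beta J_0$ and $h=\beta h_0$, and take $h\ge0$ by symmetry. The Nishimori line is $J=\beta^2$, $h=0$. The SK model is $K_{ij}=1/N$.

Let $\tau(K)=N^{-1}\sum_{i,j}K_{ij}^2$. A sequence of kernels is \emph{admissible} if $\tau(K)\to0$. Since $\tau(K)\le\max K_{ij}$, any normalized potential on a periodic lattice whose maximum tends to zero is admissible. This includes the Kac potentials and power laws mentioned above. For a $D$-regular graph, with $K_{ij}=1/D$ on the edges, $\tau(K)=1/D$.

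It is convenient to allow a separate matrix $M$ of means. Define
\begin{equation}
F(K,M,h)=\E\log\sum_\sigma\exp\Big(H_K(\sigma)+\frac12\sigma\cdot M\sigma+h\sum_i\sigma_i\Big),\qquad
H_K(\sigma)=\beta\sum_{i,j}\sqrt{K_{ij}/2}\;g_{ij}\sigma_i\sigma_j .
\end{equation}
The free energy per spin of $\mathcal H$ is $-F(K,JK,h)/(\beta N)$. For any matrices $K,K'$ with non-negative entries, Gaussian integration by parts gives
\begin{equation}
|F(K,M,h)-F(K',M',h')|\le\frac{\beta^2}{4}\|K-K'\|_1+\frac12\|M-M'\|_1+N|h-h'| ,\label{lip}
\end{equation}
where $\|\cdot\|_1$ is the sum of the absolute values of the entries.

We next recall the mean-field solution. For a probability measure $\zeta$ on $[0,1]$, write $\zeta(s)=\zeta([0,s])$ and let
\begin{gather}
\Phi_s+\frac{\beta^2}{2}\big(\Phi_{xx}+\zeta(s)\Phi_x^2\big)=0,\qquad\Phi(1,x)=\log2\cosh x,\\
dX_s=\beta^2\zeta(s)\Phi_x(s,X_s)\,ds+\beta\,dB_s,\qquad X_0=a,
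\end{gather}
with $B$ a Brownian motion. Set
\begin{gather}
m_a=\Phi_x(0,a),\qquad\chi_a=\Phi_{xx}(0,a),\qquad q_a(s)=\E\,\Phi_x(s,X_s)^2,\\
\cP(\zeta,a)=\Phi(0,a)-\frac{\beta^2}{4}\Big(1-\int s^2\zeta(ds)\Big),\qquad\cP(a)=\min_\zeta\cP(\zeta,a).
\end{gather}
We use the following known facts.
\begin{itemize}
\item[(P1)] For the SK model with $J=0$ and field $a$, $F/N\to\cP(a)$~\cite{Guerra,Talagrand}.
\item[(P2)] $\Phi$ is even in $x$, its $x$-derivatives are bounded, and $0<\Phi_{xx}\le1$. The function $\Phi$ and its $x$-derivatives depend continuously on $\zeta$ under weak convergence, uniformly in $(s,x)$~\cite{AC,JT1}. It follows that $q_a(s)$ is jointly continuous in $(\zeta,a,s)$, and that $a\mapsto m_a$ is an odd increasing bijection of $\R$ onto $(-1,1)$.
\item[(P3)] If $\zeta$ minimizes $\cP(\cdot,a)$, then $q_a(s)=s$ on the support of $\zeta$~\cite{AC,JT2}.
\end{itemize}
It\^o's formula gives $q_a'(s)=\beta^2\E\,\Phi_{xx}(s,X_s)^2$ and $\frac{d}{ds}\E\,\Phi_{xx}(s,X_s)=-\zeta(s)q_a'(s)$. Since $\Phi_{xx}=1-\Phi_x^2$ at $s=1$, integration by parts yields
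\begin{equation}
\chi_a=\int\big(1-q_a(s)\big)\,\zeta(ds).\label{chi}
\end{equation}

For the SK model with bias, Chen~\cite{Chen} proved that $F/N$ converges to
\begin{equation}
\PSK=\PSK(\beta,J,h)=\max_{0\le m\le1}\Big\{\cP(h+Jm)-\frac J2m^2\Big\}.\label{PSK}
\end{equation}
Suppose that $h>0$ and $J>0$. Let $m_*$ be a maximizer, $a_*=h+Jm_*$, and $\zeta_*$ a minimizer of $\cP(\cdot,a_*)$. The convex function $\cP(\cdot)$ touches $\cP(\zeta_*,\cdot)$ from below at $a_*$. It is therefore differentiable there, with derivative $m_{a_*}\in(0,1)$ computed with $\zeta_*$. Maximality then forces $m_*=m_{a_*}$. For $J=0$ we take $a_*=h$ and define $m_*$ by this identity. In both cases,
\begin{equation}
a_*=h+Jm_*,\qquad m_*=m_{a_*}\in(0,1),\qquad\PSK=\cP(\zeta_*,a_*)-\frac J2m_*^2 .\label{star}
\end{equation}

\section{Coarse graining by random sampling}

The coarse graining of Refs.~\cite{Mori,OO} needs a potential that varies slowly in space. We replace it by a procedure that needs no geometry: keep each site with probability $1/n$, and make $n$ copies of every site kept.

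For a kernel $K'$ on $N'$ sites, the \emph{block kernel} $\widehat{K'}$ on the $nN'$ sites $(i,b)$, $1\le b\le n$, has entries $K'_{ij}/n$ between $(i,b)$ and $(j,c)$. An empty system has $F=0$.

\begin{lemma}\label{sampling}
Fix $n\ge2$, $\beta$, $h$ and $J,\varepsilon\ge0$. There is a function $\omega$ with $\omega(\tau)\to0$ as $\tau\to0$ such that the following holds. For any kernels $K,Q$ on $N$ sites with $\tau(K),\tau(Q)\le\tau$, there are random kernels $K',Q'$ on a random number $N'$ of sites, with $\E\,nN'=N$, such that
\begin{equation}
\big|F(K,JK+\varepsilon Q,h)-\E F(\widehat{K'},J\widehat{K'}+\varepsilon\widehat{Q'},h)\big|\le N\omega(\tau).
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof depend only on the fixed parameters. We set the diagonals of $K$ and $Q$ to zero, which costs at most $CN\sqrt\tau$ by Eq.~(\ref{lip}), and put $M=JK+\varepsilon Q$. For $\bm n=(n_1,\dots,n_N)$, let $F(\bm n)$ refer to the system with $n_i$ copies of site $i$, in which copies of $i$ and $j$ are coupled through $K_{ij}$ and $M_{ij}$ with independent disorder. We take the $n_i$ independent with law $\nu$ on $\{0,\dots,n\}$. We will show that, to leading order, $\E F(\bm n)$ is the same for all $\nu$ with mean one.

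\emph{Adding one copy.} One more copy of $i$ increases $F(\bm n)$ by
\begin{equation}
\Delta_i=\E\log\Big\langle2\cosh\Big(y_i(\sigma)+h+\sum_jM_{ij}\sum_c\sigma_{jc}\Big)\Big\rangle\in[0,C].
\end{equation}
Here $\langle\cdot\rangle$ is the Gibbs average before the addition, and $y_i$ is an independent Gaussian process with covariance $\beta^2\sum_jK_{ij}\sum_c\sigma_{jc}\sigma'_{jc}$. Replacing $\langle\cdot\rangle$ by the empirical mean over $r$ replicas changes $\Delta_i$ by at most $C/\sqrt r$, because the logarithm is Lipschitz on $[2,\infty)$ and the integrand has a bounded second moment. Hence
\begin{equation}
\big|\Delta_i-\E\langle\Psi((Kz)_i,(Mz')_i)\rangle\big|\le\frac{C}{\sqrt r},\qquad
\Psi(R,u)=\E\log\frac1r\sum_{p=1}^r2\cosh(y^p+h+u^p),
\end{equation}
where $y\sim\mathcal N(0,\beta^2R)$, $z_j=(\sum_c\sigma^p_{jc}\sigma^{p'}_{jc})_{p,p'\le r}$ and $z'_j=(\sum_c\sigma^p_{jc})_{p\le r}$. By Gaussian interpolation, $\Psi$ is Lipschitz on positive semidefinite $R$ and $u\in\R^r$, with a constant depending on $r$.

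Fix $k$ and let $\xi_i=\bm1\{n_i=k\}-\nu(k)$. The arrays $(z,z')$ lie in a deterministic set: each $z_j$ is positive semidefinite and all entries are bounded by $n$. Take the supremum over this set. Symmetrization and the Sudakov-Fernique inequality~\cite{LT} give, with standard Gaussian vectors $\gamma$,
\begin{equation}
\E\sup_{z,z'}\Big[\pm\sum_i\xi_i\Psi((Kz)_i,(Mz')_i)\Big]
\le C\,\E\sup_{z,z'}\sum_i\gamma_i\Psi((Kz)_i,(Mz')_i)
\le C_r\,\E\big(\|K\gamma\|_1+\|M\gamma\|_1\big)\le C_r'N\sqrt\tau .
\end{equation}
Therefore
\begin{equation}
\frac1N\Big|\E\sum_i\xi_i\Delta_i\Big|\le\delta:=\inf_r\Big(\frac C{\sqrt r}+C'_r\sqrt\tau\Big),\label{decor}
\end{equation}
and $\delta\to0$ as $\tau\to0$.

\emph{Changing $\nu$.} Let $\nu$ have mean one, let $\bar\nu$ be the binomial law with parameters $(n,1/n)$, and use $\nu_t=(1-t)\nu+t\bar\nu$. With $e_k=N^{-1}\sum_i\E[F(\bm n)\mid n_i=k]$, we have
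\begin{equation}
\frac d{dt}\frac{\E F(\bm n)}N=\sum_k\big(\bar\nu(k)-\nu(k)\big)e_k,\qquad
e_{k+1}-e_k=\frac{1}{N\nu_t(k)}\E\sum_i\bm1\{n_i=k\}\Delta_i .
\end{equation}
By Eq.~(\ref{decor}), $e_{k+1}-e_k$ differs from $N^{-1}\E\sum_i\Delta_i$ by at most $C\min(1,\delta/t)$. Thus $e_k$ is affine in $k$ up to such an error. An affine function does not contribute to the derivative, since $\nu$ and $\bar\nu$ have the same mass and mean. So $\E F(\bm n)/N$ changes by at most $C\int_0^1\min(1,\delta/t)\,dt$, which tends to zero with $\tau$.

We apply this to the point mass at $1$, which gives the original system, and to the law with mass $1/n$ at $n$ and the rest at $0$. The latter gives a block model on $I=\{i:n_i=n\}$ with matrices $(nK_{ij})_{i,j\in I}$ and $(nQ_{ij})_{i,j\in I}$.

\emph{Restoring the row sums.} Let $R_i=n\sum_{j\in I}K_{ij}$. It is independent of the event $i\in I$, and its mean and variance give $\E\sum_{i\in I}|R_i-1|\le CN\sqrt\tau$. Divide each entry $nK_{ij}$ by $\max(1,R_i,R_j)$, which leaves row sums $1-d_i\le1$. Then add $d_id_j/\sum_ld_l$ unless all $d_i$ vanish. The result is a kernel $K'$ at $\|\cdot\|_1$-distance at most $3\sum_{i\in I}|R_i-1|$. Construct $Q'$ in the same way and apply Eq.~(\ref{lip}).
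\end{proof}

\section{Gibbs-Bogoliubov inequality away from Nishimori line}

On the Nishimori line, the Gibbs-Bogoliubov inequality comes from convexity in the strength of the couplings. Away from it, a substitute is obtained by fixing the disorder average of the Gibbs measure. For a probability measure $\mu$ on the configurations, with $\mu(v)=\sum_\sigma\mu(\sigma)v(\sigma)$, define
\begin{equation}
W(K,\mu)=\inf_v\Big\{\E\log\sum_\sigma e^{H_K(\sigma)+v(\sigma)}-\mu(v)\Big\},
\end{equation}
where $v$ ranges over all deterministic functions of $\sigma$.

\subsection{Results}

\begin{lemma}\label{concave}
Let $\mu$ be a probability measure with full support on a finite set $\Omega$. Let $\xi\in\R^\Omega$ have a log-concave law, and let $Y_t$ be an independent centered Gaussian vector with covariance $(1-t)\Sigma_0+t\Sigma_1$. Then
\begin{equation}
W(t)=\inf_{v\in\R^\Omega}\Big\{\E\log\sum_{\omega\in\Omega}e^{\xi(\omega)+Y_t(\omega)+v(\omega)}-\mu(v)\Big\}
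\end{equation}
is concave on $[0,1]$.
\end{lemma}

\begin{lemma}\label{GB}
Let $K$ be a kernel, $\zeta$ a probability measure on $[0,1]$, and $a_1,\dots,a_N\in\R$. If $\mu$ is the product measure with means $m_{a_i}$, then
\begin{equation}
W(K,\mu)\le\sum_i\big[\cP(\zeta,a_i)-a_im_{a_i}\big]-\frac{\beta^2}{4}\sum_{i,j}K_{ij}\int\big(q_{a_i}(s)-s\big)\big(q_{a_j}(s)-s\big)\zeta(ds).\label{GBeq}
\end{equation}
\end{lemma}

The last term is the remainder of Guerra's interpolation~\cite{Guerra}, but evaluated in the trial system. It is explicit, so it need not have a sign.

\begin{remark}
These lemmas are finite-size versions of recent ideas. Concavity of the one-spin functional was proved in Ref.~\cite{CIM} for centered spins and in Ref.~\cite{BM} at fixed magnetization. Concavity in the variances for gauge-symmetric Ising systems appears as Lemma 1.1 of Ref.~\cite{LR}. The use of Brascamp-Lieb inequalities in this circle of problems goes back to Ref.~\cite{AL}. We give proofs because we need bounds that are uniform in the number of species.
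\end{remark}

\subsection{Proof of Lemma \ref{concave}}

We may add a small independent standard Gaussian vector to $\xi$, since this changes $W$ uniformly little. Subtract the coordinate of one point of $\Omega$ from the other $n=|\Omega|-1$ coordinates. Up to a constant, we obtain
\begin{equation}
W(t)=\min_{v\in\R^n}\{\E\Lambda(x)-\mu\cdot v\},\qquad\Lambda(x)=\log\Big(1+\sum_je^{x_j}\Big).
\end{equation}
Here $x$ is $v$ plus a random vector. It has a smooth positive density $e^{-V}$ with $V$ convex, and the covariance of its Gaussian part is affine in $t$, with slope $\Theta$.

In this proof, $\pi=\nabla\Lambda$ and $\chi=\nabla^2\Lambda=\operatorname{diag}\pi-\pi\pi^{\mathsf T}>0$. The minimizer is unique and smooth in $t$. Hence
\begin{equation}
W''(t)=\min_{w\in\R^n}\E\,D_w^2\Lambda,\qquad D_w=\frac12\sum_{k,l}\Theta_{kl}\partial_k\partial_l+w\cdot\nabla .
\end{equation}
Let $b$ be the diagonal of $\Theta$ and $y=w+b/2-\Theta\pi$. Then $\nabla D_w\Lambda=\chi y$ and $\nabla\Tr(\Theta\chi)=\chi(b-2\Theta\pi)$, which give
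\begin{equation}
D_w^2\Lambda=y\cdot\chi y-\frac12\Tr(\Theta\chi\Theta\chi).
\end{equation}
Use the inner product $(u,u')=\E[u\cdot\chi u']$ on $\R^n$-valued functions, and choose $w$ so that $y$ is orthogonal to the constants. It remains to prove
\begin{equation}
\|y\|^2\le\frac12\E\Tr(\Theta\chi\Theta\chi).\label{BL}
\end{equation}
This is a matrix Brascamp-Lieb inequality, and we follow the $L^2$ method of Cordero-Erausquin~\cite{CE}.

The adjoint of $\partial_k$ is $-\delta_k$, where $\delta_k=\partial_k+\Gamma_k-\partial_kV$ and $\Gamma_k=\chi^{-1}\partial_k\chi$. Direct differentiation gives, for a fixed vector $f$,
\begin{equation}
\Gamma_kf=f_ke_k-\pi_kf-(\pi\cdot f)e_k,\qquad-(\partial_l\Gamma_k)f=\chi_{kl}f+(\chi f)_le_k .
\end{equation}
Let $\cA=\sum_k\delta_k\partial_k$. For smooth compactly supported $u$, let $T$ be the matrix with columns $\partial_ku$ and $S=(T+T^{\mathsf T})/2$. Two integrations by parts give
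\begin{align}
\|\cA u\|^2&=\sum_{k,l}\|\partial_k\partial_lu\|^2+\sum_{k,l}\big((\partial_k\partial_lV-\partial_l\Gamma_k)\partial_ku,\partial_lu\big)\nonumber\\
&\ge\E\big[\Tr(T^{\mathsf T}\chi T\chi)+\Tr(T\chi T\chi)\big]=2\,\E\Tr(S\chi S\chi).
\end{align}
Since $\partial_ky=-\Theta\chi e_k$, the Cauchy-Schwarz inequality yields
\begin{equation}
(y,\cA u)=\E\Tr(\chi\Theta\chi S)\le\Big(\frac12\E\Tr(\Theta\chi\Theta\chi)\Big)^{1/2}\|\cA u\| .\label{dual}
\end{equation}

Suppose that $f$ has finite norm and is orthogonal to every $\cA u$. Then $\cA f=0$, and $f$ is smooth by elliptic regularity. For a compactly supported cutoff $\vartheta$, we have $\sum_k\|\partial_k(\vartheta f)\|^2=\sum_k\|(\partial_k\vartheta)f\|^2$. Letting $\vartheta\uparrow1$ with $\sup|\nabla\vartheta|\to0$ shows that $f$ is constant. Thus $y$ is a limit of functions $\cA u$, and Eq.~(\ref{dual}) implies Eq.~(\ref{BL}). \qed

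\subsection{Proof of Lemma \ref{GB}}

By (P2), we may assume that $\zeta$ has finitely many atoms $s_0<\dots<s_k$; in the approximation we keep the means $m_{a_i}$ fixed and let the $a_i$ vary. Let $(w_\alpha)_{\alpha\in\mathbb N^k}$ be the normalized Ruelle cascade with parameters $\zeta_l=\zeta(s_{l-1})$, $1\le l\le k$. Let $z_i(\alpha)$ be independent centered Gaussian processes with covariance $s_{\alpha\wedge\alpha'}$, where $\alpha\wedge\alpha'$ is the number of common initial coordinates. Define
\begin{equation}
U(t,v)=\E\log\sum_{\sigma,\alpha}w_\alpha\exp\Big(\sqrt t\,H_K(\sigma)+\beta\sqrt{1-t}\sum_iz_i(\alpha)\sigma_i+v(\sigma)\Big),\qquad W(t)=\inf_v\{U(t,v)-\mu(v)\}.
\end{equation}
Then $W(1)=W(K,\mu)$.

\emph{$W$ is concave.} Before normalization, the weight of a leaf is a product, along its branch, of points of Poisson processes with intensities $\zeta_lu^{-1-\zeta_l}du$. Keep only the $R$ largest points at each vertex, and label them in random order. Their logarithms have the law of $\big((E_j-\log G)/\zeta_l\big)_{j\le R}$, where the $E_j$ are standard exponential and $G$ is an independent Gamma variable of shape $R+1$. This law is log-concave and exchangeable.

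Lemma \ref{concave} therefore applies to the truncated model, with $\mu$ times the uniform measure on the leaves. By convexity in $v$ and invariance under automorphisms of the tree, its infimum can be restricted to functions of $\sigma$ alone.

It remains to remove the truncation. Let $\alpha_0$ be the leaf reached by always taking the largest point. The sums over $\sigma$ at two leaves have a ratio bounded, independently of $v$, by a variable of bounded mean. By Jensen's inequality, the truncation changes $U$ by at most $\E\log(1+C\sum_{\alpha\ \mathrm{discarded}}w_\alpha/w_{\alpha_0})$, where $C$ does not depend on $v$ or $R$. This tends to zero as $R\to\infty$ by dominated convergence, so $W$ is concave.

\emph{The tangent at $t=0$.} Take $v_0(\sigma)=\sum_ia_i\sigma_i$. At $(0,v_0)$ the cascade recursion is additive over the sites, and the standard one- and two-replica formulas~\cite{Panchenko,PT} give the following. First,
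\begin{equation}
U(0,v_0)=\sum_i\Phi(0,a_i)-\frac{\beta^2N}{2}(1-s_k).
\end{equation}
Second, $\sigma$ has law $\mu$ under $\E\langle\cdot\rangle$. Third, for any set $I$ of sites,
\begin{equation}
\E\Big\langle\bm1\{\alpha\wedge\alpha'=l\}\prod_{i\in I}\sigma_i\sigma_i'\Big\rangle=\zeta(\{s_l\})\prod_{i\in I}q_{a_i}(s_l).
\end{equation}
By the second property, $v_0$ attains the infimum in $W(0)$. Concavity and $W(t)\le U(t,v_0)-\mu(v_0)$ then give
\begin{equation}
W(1)\le U(0,v_0)-\mu(v_0)+\partial_tU(0,v_0).
\end{equation}
Gaussian integration by parts, with $1\ge q_{a_i}^2$ for the terms $i=j$, gives
\begin{equation}
\partial_tU(0,v_0)\le\frac{\beta^2}{4}\sum_{i,j}K_{ij}\Big(1-\int q_{a_i}q_{a_j}\,d\zeta\Big)-\frac{\beta^2}{2}\sum_i\Big(s_k-\int s\,q_{a_i}(s)\,\zeta(ds)\Big).
\end{equation}
Adding these expressions and using the unit row sums, we obtain Eq.~(\ref{GBeq}). \qed

\section{Complete results for any bias and field}

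\subsection{Results}

We first state two inequalities in opposite directions.

\begin{lemma}\label{lower}
Let $h>0$ and $J\ge0$. For any admissible sequence $K$,
\begin{equation}
\liminf N^{-1}F(K,JK,h)\ge\PSK .
\end{equation}
\end{lemma}

\begin{lemma}\label{upper}
Let $h>0$ and $J\ge0$. There is $\varepsilon_0>0$ such that, for $0\le\varepsilon\le\varepsilon_0$ and any admissible sequences $K$ and $Q$ on the same sites,
\begin{equation}
\limsup N^{-1}F(K,JK+\varepsilon Q,h-\varepsilon m_*)\le\PSK-\frac\varepsilon2m_*^2 .
\end{equation}
\end{lemma}

Take $\varepsilon=0$. Both $F/N$ and $\PSK$ are Lipschitz in $h$ with constant one, so the case $h=0$ follows by letting $h\downarrow0$. This proves our main result.

\begin{theorem}\label{main}
For every $\beta>0$, $J\ge0$ and $h\ge0$, and any admissible sequence of kernels,
\begin{equation}
\lim N^{-1}F(K,JK,h)=\PSK(\beta,J,h).
\end{equation}
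Thus the free energy per spin converges to that of the SK model with the same temperature, bias and field.
\end{theorem}

\begin{remark}
Since the sequence is arbitrary, the convergence is uniform over kernels with $\tau(K)\le\tau$ as $\tau\to0$. Iterated limits, such as the van der Waals limit, are therefore included. The free energy per spin is within $\beta^{-1}\log2$ of the ground-state energy per spin, so the equivalence also holds at zero temperature.
\end{remark}

The parameter $\varepsilon$ gives information on the order parameter.

\begin{theorem}\label{local}
Let $h>0$ and $J\ge0$, and let $\langle\cdot\rangle$ be the Gibbs average of $\mathcal H$ for an admissible sequence $K$. For any admissible sequence $Q$ on the same sites,
\begin{equation}
\lim\frac1N\sum_i\E\Big\langle\Big(\sum_jQ_{ij}\sigma_j-m_*\Big)^2\Big\rangle=0 .\label{localeq}
\end{equation}
\end{theorem}

Indeed, $Q^2$ is a kernel with $\tau(Q^2)\le\tau(Q)$. By Jensen's inequality, the quantity under the limit in Eq.~(\ref{localeq}), multiplied by $\varepsilon/2$, is at most
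\[
N^{-1}\big[F(K,JK+\varepsilon Q^2,h-\varepsilon m_*)-F(K,JK,h)\big]+\frac\varepsilon2m_*^2 .
\]
Its upper limit is non-positive by Lemmas \ref{lower} and \ref{upper}. So the magnetization is not modulated on any scale that contains many spins.

Lemma \ref{upper} rests on two properties of the Parisi equation.

\begin{lemma}\label{mono}
For every $\zeta$ and $s$, the functions $q_a(s)$ and $(1-q_a(s))/(1-m_a^2)$ are non-decreasing in $a\ge0$. Consequently, by Eq.~(\ref{chi}), $\chi_a$ is non-increasing and $\chi_a/(1-m_a^2)$ is non-decreasing in $a\ge0$.
\end{lemma}

The monotonicity of $q_a(s)$ is of a known type~\cite{Panchenko05}. The monotonicity of the ratio is what allows us to bound the response of the overlap by that of the magnetization.

For the second property, let $h>0$ and $\zeta=\zeta_*$, and write
\begin{equation}
\delta m_a=m_a-m_*,\qquad\delta q_a=q_a-q_{a_*},\qquad D(a)=\Phi(0,a_*)-\Phi(0,a)-m_a(a_*-a).
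\end{equation}
The quantity $D(a)$ is the single-site cost of moving the magnetization from $m_*$ to $m_a$.

\begin{lemma}[Two-point inequality]\label{pair}
Let $\theta=\max\{Jm_*/a_*,\,2m_*/(1+m_*)\}$, so that $\theta<1$. For all $a,a'\ge0$,
\begin{gather}
D(a)\ge\frac{a_*}{2m_*}\,\delta m_a^2,\label{GHS}\\
J\,\delta m_a\,\delta m_{a'}-\frac{\beta^2}{2}\int\delta q_a\,\delta q_{a'}\,d\zeta_*\le\theta\,\big[D(a)+D(a')\big].\label{paireq}
\end{gather}
\end{lemma}

\subsection{Proof of Lemma \ref{mono}}

By (P2), it is enough to treat $\zeta$ with finitely many atoms. All functions below are then smooth between the atoms. Write $m=\Phi_x$, $\chi=\Phi_{xx}$, $\eta=1-m^2$ and
\[
\cL=\beta^{-2}\partial_s+\frac12\partial_x^2+\zeta m\,\partial_x .
\]
The Parisi equation gives
\begin{equation}
\cL m=0,\qquad\cL\eta=-\chi^2,\qquad\cL\chi=-\zeta\chi^2,\qquad\cL\chi_x=-3\zeta\chi\chi_x .
\end{equation}
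Fix $t\in[0,1]$, and for $s\le t$ let $\kappa(s,x)=\E[\eta(t,X_t)\mid X_s=x]$. Then $\kappa(0,a)=1-q_a(t)$, $\cL\kappa=0$ and $\cL\kappa_x=-\zeta\chi\kappa_x$. Since $\cL\eta\le0$, the Feynman-Kac formula and the terminal conditions give
\begin{equation}
0<\kappa\le\eta,\qquad\chi+|\chi_x|+|\kappa_x|\le C\eta .\label{bounds}
\end{equation}

We use the maximum principle in the following form. Let $u$ be bounded and odd in $x$. Suppose that $\cL u+bu_x+cu\ge0$ for $x>0$, with $b$ and $c$ bounded, and that $u\le0$ for $x>0$ at the terminal time. Then $u\le0$ for $x>0$ at all earlier times. In each of the three applications below, the required bounds follow from Eq.~(\ref{bounds}).

First take $u=\kappa_x$, which equals $-2m\chi$ at time $t$. We find $\kappa_x\le0$ for $x>0$, which is the first claim.

Next let $\varphi=\arcsin m$, so that $\cL\varphi=\frac12\varphi_x^2\tan\varphi$. Differentiate twice, and use $\chi=\varphi_x\cos\varphi$ and $\chi_x\varphi_x=\chi\varphi_{xx}-m\varphi_x^3$. For $u=\varphi_{xx}$, we obtain
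\begin{equation}
\cL u-\frac{m\chi}{\eta}u_x+\Big(3\zeta\chi-\frac{5\chi^2}{2\eta^2}\Big)u=\Big(\frac{\varphi_x^4}{\eta}+u^2\Big)\tan\varphi+\zeta m\varphi_x^3 .
\end{equation}
The right-hand side is non-negative for $x>0$, and $\varphi_x(1,x)=1/\cosh x$ is decreasing there. Hence $\varphi_{xx}\le0$ for $x>0$. Thus $k=\varphi_x^2=\chi^2/\eta$ is non-increasing in $x>0$.

Finally, the ratio $\rho=\kappa/\eta$ satisfies
\begin{equation}
\cL\rho-\frac{2m\chi}{\eta}\rho_x-k\rho=0,\qquad\rho(t,x)=1 .
\end{equation}
For $u=-\rho_x$, differentiation gives
\begin{equation}
\cL u-\frac{2m\chi}{\eta}u_x+\Big(\zeta\chi-k-\partial_x\frac{2m\chi}{\eta}\Big)u=-k_x\rho\ge0\qquad(x>0).
\end{equation}
Since $u=0$ at time $t$, we conclude that $\rho_x\ge0$ for $x>0$. This is the second claim. \qed

\subsection{Proof of Lemma \ref{pair}}

Let $A:[0,1)\to[0,\infty)$ be the inverse of $a\mapsto m_a$, and write $\chi_*=\chi_{a_*}$. Since $D'(a)=(a-a_*)\chi_a$,
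\begin{equation}
D(a)=\int_{m_*}^{m_a}\big(A(m)-a_*\big)\,dm .\label{Dint}
\end{equation}
By Lemma \ref{mono}, $A$ is convex, and $A(0)=0$. Hence $|A(m)-a_*|\ge(a_*/m_*)|m-m_*|$, which proves Eq.~(\ref{GHS}).

\emph{Fields on the same side of $a_*$.} Here $\delta q_a\,\delta q_{a'}\ge0$ pointwise by Lemma \ref{mono}. The left-hand side of Eq.~(\ref{paireq}) is thus at most $\frac J2(\delta m_a^2+\delta m_{a'}^2)$, and Eq.~(\ref{GHS}) completes this case.

\emph{Fields on opposite sides.} Let $a<a_*<a'$, $x=m_*-m_a$ and $y=m_{a'}-m_*$. Now the term containing $J$ is non-positive, and we must bound the overlap term. Put $\rho_*(s)=(1-q_{a_*}(s))/(1-m_*^2)$. Lemma \ref{mono} gives
\[
1-q_a\le\rho_*(1-m_a^2),\qquad1-q_{a'}\ge\rho_*(1-m_{a'}^2).
\]
Therefore
\begin{equation}
0\le-\delta q_a\le\rho_*(m_*^2-m_a^2)\le2m_*\rho_*x,\qquad0\le\delta q_{a'}\le\rho_*(m_{a'}^2-m_*^2)\le(1+m_*)\rho_*y .\label{resp}
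\end{equation}

We estimate $\int\rho_*^2\,d\zeta_*$ by self-consistency. Let $s_0$ be the smallest point of the support of $\zeta_*$. By (P3), $s_0=q_{a_*}(s_0)\ge m_*^2>0$. For $s<s_0$ we have $\zeta_*(s)=0$, so $\E\,\Phi_{xx}(s,X_s)=\chi_*$. Hence
\begin{equation}
s_0-m_*^2=\beta^2\int_0^{s_0}\E\,\Phi_{xx}(s,X_s)^2\,ds\ge\beta^2s_0\chi_*^2 .
\end{equation}
On the support, $1-q_{a_*}(s)=1-s\le1-s_0$. With Eq.~(\ref{chi}), it follows that
\begin{equation}
\beta^2\chi_*\int\rho_*^2\,d\zeta_*\le\frac{\beta^2\chi_*^2(1-s_0)}{(1-m_*^2)^2}\le\frac{1+m_*^2-s_0-m_*^2/s_0}{(1-m_*^2)^2}\le\frac1{(1+m_*)^2},\label{self}
\end{equation}
where the last step uses $s_0+m_*^2/s_0\ge2m_*$. Equations (\ref{resp}) and (\ref{self}) give
\begin{equation}
-\frac{\beta^2}{2}\int\delta q_a\,\delta q_{a'}\,d\zeta_*\le\frac{2m_*}{1+m_*}\,\frac{xy}{2\chi_*}.
\end{equation}

It remains to show that $D(a)+D(a')\ge xy/(2\chi_*)$. Convexity of $A$ gives $D(a')\ge y^2/(2\chi_*)$, which suffices if $x\le y$. Suppose that $x>y$. By Lemma \ref{mono}, $(1-m^2)A'(m)$ is non-increasing. For $0\le u\le y\le1-m_*$, this implies
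\begin{equation}
A'(m_*-u)\ge\frac{1}{\chi_*}\,\frac{1-m_*^2}{1-(m_*-u)^2}\ge\frac1{\chi_*}\,\frac{1-m_*}{1-m_*+u}\ge\frac1{2\chi_*}.
\end{equation}
By Eq.~(\ref{Dint}),
\[
D(a)=\int_0^x(x-u)A'(m_*-u)\,du\ge\frac{xy-y^2/2}{2\chi_*}.
\]
Adding the bound on $D(a')$ completes the proof. \qed

\subsection{Proof of Lemma \ref{upper}}

Set $\varepsilon_0=(1-\theta)h$. Let $K$ and $Q$ be arbitrary kernels on $N/n$ sites, and consider their block kernels on $N$ sites. We prove
\begin{equation}
N^{-1}F(\widehat K,J\widehat K+\varepsilon\widehat Q,h-\varepsilon m_*)\le\PSK-\frac\varepsilon2m_*^2+Cn^{-1/4},\label{block}
\end{equation}
with $C$ depending only on $\beta,J,h$. The lemma then follows from Lemma \ref{sampling}, by letting $\tau\to0$ and afterwards $n\to\infty$.

\emph{Fixing the block magnetizations.} Let $\Omega_{\bm m}$ be the set of configurations with block magnetizations $\bm m=(m_i)$. Define
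\begin{equation}
G(\bm m)=\E\log\sum_{\sigma\in\Omega_{\bm m}}e^{H_{\widehat K}(\sigma)},\qquad e(\bm m)=\frac12\bm m\cdot(JK+\varepsilon Q)\bm m+(h-\varepsilon m_*)\sum_im_i .
\end{equation}
There are $(n+1)^{N/n}$ values of $\bm m$. Each restricted log-partition function is Lipschitz in the disorder with constant $\beta\sqrt{N/2}$. Gaussian concentration therefore gives
\begin{equation}
F\le\max_{\bm m}\big[G(\bm m)+n\,e(\bm m)\big]+\frac Nn\log(n+1)+\beta N\sqrt{\frac{\log(n+1)}n}.\label{slices}
\end{equation}

\emph{Passing to a product measure.} Let $\ell=\frac n2\sum_i|m_i-m_i'|$. Choose a map $\phi:\Omega_{\bm m}\to\Omega_{\bm m'}$ that flips $\ell$ spins. Each point has at most $\binom N\ell\le e^{2\sqrt{N\ell}}$ preimages. Moreover, $H_{\widehat K}(\sigma)-H_{\widehat K}(\phi\sigma)$ has variance at most $4\beta^2\ell$, so its expected maximum over $\sigma$ is at most $3\beta\sqrt{N\ell}$. Hence
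\begin{equation}
G(\bm m)\le G(\bm m')+(2+3\beta)\sqrt{N\ell}.\label{cont}
\end{equation}

Fix $\bm m$, and let $\mu$ be the product measure with mean $\tilde m_i=(1-1/n)m_i\in(-1,1)$ in block $i$. Permutations within blocks act transitively on $\Omega_{\bm m'}$, so the disorder average of the restricted Gibbs measure is uniform. For any $v$, Jensen's inequality then gives
\begin{equation}
\E\log\sum_\sigma e^{H_{\widehat K}(\sigma)+v(\sigma)}\ge G(\bm m')+\mu(v\mid\Omega_{\bm m'}).
\end{equation}
Average over $\bm m'$ with the weights $\mu(\Omega_{\bm m'})$. The mean of $\ell$ is at most $Nn^{-1/2}$, so Eq.~(\ref{cont}) yields
\begin{equation}
G(\bm m)\le W(\widehat K,\mu)+CNn^{-1/4}.\label{GW}
\end{equation}

\emph{Optimizing the profile.} Apply Lemma \ref{GB} with $\zeta=\zeta_*$, choosing the field in block $i$ so that the mean is $\tilde m_i$. The right-hand side of Eq.~(\ref{GBeq}) is even in each field. We may therefore express it through the fields $a_i\ge0$ with $m_{a_i}=|\tilde m_i|$. Since all coefficients of $e$ are non-negative, $n\,e(\bm m)\le n\,e((m_{a_i}))+CN/n$.

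By (P3), $q_{a_i}(s)-s=\delta q_{a_i}(s)$ on the support of $\zeta_*$. Also,
\[
\cP(\zeta_*,a)-am_a=\cP(\zeta_*,a_*)-a_*m_a-D(a).
\]
Using Eq.~(\ref{star}) and the unit row sums, we obtain
\begin{align}
\frac1nW(\widehat K,\mu)+e((m_{a_i}))\le{}&\frac Nn\Big(\PSK-\frac\varepsilon2m_*^2\Big)-\sum_iD(a_i)+\frac\varepsilon2\sum_{i,j}Q_{ij}\,\delta m_{a_i}\delta m_{a_j}\nonumber\\
&+\frac12\sum_{i,j}K_{ij}\Big[J\,\delta m_{a_i}\delta m_{a_j}-\frac{\beta^2}{2}\int\delta q_{a_i}\delta q_{a_j}\,d\zeta_*\Big].
\end{align}
By Eq.~(\ref{paireq}), the second line is at most $\theta\sum_iD(a_i)$. By Eq.~(\ref{GHS}), the term containing $Q$ is at most
\[
\frac\varepsilon2\sum_i\delta m_{a_i}^2\le\frac{\varepsilon m_*}{a_*}\sum_iD(a_i)\le(1-\theta)\sum_iD(a_i).
\]
These two contributions are cancelled by $-\sum_iD(a_i)$. Together with Eqs.~(\ref{slices}) and (\ref{GW}), this proves Eq.~(\ref{block}). \qed

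\subsection{Proof of Lemma \ref{lower}}

We use the comparison with independent blocks of Franz and Toninelli~\cite{FT}, at fixed magnetization. Let $F_n(J,h)$ be the value of $F$ for the SK model on $n$ sites, and let $G_n(m)$ be the function $G$ for a single block. By the argument for Eq.~(\ref{slices}), there is $m$ such that
\begin{equation}
G_n(m)+n\Big(\frac J2m^2+hm\Big)\ge F_n(J,h)-o(n)\ge F_n(0,a_*)-\frac{nJ}{2}m_*^2-o(n)=n\PSK-o(n).
\end{equation}
The second inequality uses $x^2\ge2m_*x-m_*^2$, and the last equality uses (P1).

In a block model, restrict every block to this magnetization $m$. The non-random part of the exponent is then $N(Jm^2/2+hm)$. In terms of the block overlaps $R_i$, the covariance of $H_{\widehat K}$ satisfies
\[
\frac{\beta^2n}{2}\sum_{i,j}K_{ij}R_iR_j\le\frac{\beta^2n}{2}\sum_iR_i^2,
\]
with equality for identical configurations. The right-hand side is the covariance for independent blocks. Gaussian interpolation thus gives $G(m,\dots,m)\ge(N/n)G_n(m)$.

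Therefore $N^{-1}F(\widehat K,J\widehat K,h)\ge\PSK-o(1)$ as $n\to\infty$, uniformly in $K$. Lemma \ref{sampling} completes the proof. \qed

\section{Limits of the equivalence}

\subsection{Results}

The first result shows that admissibility is necessary. Recall that $\PSK(\beta,0,0)=\log2+\beta^2/4$ for $\beta\le1$.

\begin{theorem}\label{necessary}
There is a universal constant $c>0$ such that, for $0<\beta\le1$ and every kernel $K$,
\begin{equation}
N^{-1}F(K,0,0)\le\PSK(\beta,0,0)-c\beta^4\tau(K).
\end{equation}
Hence a sequence of kernels gives the SK free energy for all $\beta>0$ and $J,h\ge0$ if and only if it is admissible.
\end{theorem}

The second result concerns the proportionality of mean and variance. Divide the sites into two equal halves. Let $K_{ij}=2/N$ when $i$ and $j$ lie in different halves, and $Q_{ij}=2/N$ when they lie in the same half, all other entries being zero. Both sequences are admissible.

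\begin{theorem}\label{counter}
Let $1/2<\beta^2<1$. For all $J>1$ sufficiently close to $1$,
\begin{equation}
\liminf N^{-1}F(K,JQ,0)>\PSK(\beta,J,0).
\end{equation}
\end{theorem}

By Theorem \ref{main}, the same pair of kernels gives the mean-field value when $J=0$, and it also does so when the disorder is switched off.

\subsection{Proof of Theorem \ref{necessary}}

For $i<j$, the total coupling has the law of $\beta\sqrt{K_{ij}}\,g$ with $g$ standard Gaussian. The diagonal terms contribute a constant of mean zero. Apply Jensen's inequality to the average over the signs of the couplings. This gives
\begin{equation}
F(K,0,0)\le N\log2+\sum_{i<j}\E\log\cosh\big(\beta\sqrt{K_{ij}}\,g\big).
\end{equation}
The function $x^{-2}\big(x/2-\E\log\cosh(\sqrt x\,g)\big)$ is positive and continuous on $(0,1]$ and tends to $1/4$ at zero. It is therefore at least $2c$ for some $c\in(0,1/4]$. The sum above is then at most
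\[
\frac{\beta^2}{4}\Big(N-\sum_iK_{ii}\Big)-c\beta^4\sum_{i\ne j}K_{ij}^2\le\frac{\beta^2N}{4}-c\beta^4N\tau(K).
\]
\qed

\subsection{Proof of Theorem \ref{counter}}

Let $\Delta(\beta,J)=\PSK(\beta,J,0)-\log2-\beta^2/4$. We compare the model with two independent SK models at different temperatures, an idea used for layered spin glasses in Ref.~\cite{ACM}. In terms of the overlaps of the halves, the covariance of $H_K$ satisfies
\begin{equation}
\frac{N\beta^2}{2}R_1R_2\le\frac N4\big(\beta^4R_1^2+R_2^2\big).
\end{equation}
The right-hand side is the covariance of independent SK models on the halves, with $\beta$ replaced by $\beta^2$ and by $1$. The term $JQ$ gives each half the bias $J$. Gaussian interpolation, keeping the difference of the variances, yields
\begin{equation}
\liminf N^{-1}F(K,JQ,0)-\log2-\frac{\beta^2}{4}\ge\frac12\Delta(\beta^2,J)+\frac12\Delta(1,J)\ge\frac12\Delta(\beta^2,J).\label{two}
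\end{equation}

For $\beta<1$, we have $q_a'\le\beta^2<1$. By (P3), the minimizing $\zeta$ is then a point mass, at some $q\le a^2/(1-\beta^2)$. Thus
\[
\cP(a)=\min_q\Big\{\E\log2\cosh(a+\beta\sqrt q\,g)+\frac{\beta^2}{4}(1-q)^2\Big\}.
\]
Inserting $\log\cosh x=x^2/2-x^4/12+O(x^6)$ and minimizing over $q=O(a^2)$, we find
\begin{equation}
\cP(a)-\cP(0)=\frac{a^2}{2}-b(\beta)a^4+O(a^6),\qquad b(\beta)=\frac{1+2\beta^2}{12(1-\beta^2)}.
\end{equation}
The choice $q=0$ shows that $\cP(a)-\cP(0)\le\log\cosh a$. Hence the maximizer in Eq.~(\ref{PSK}) tends to zero as $J\downarrow1$, and
\begin{equation}
\Delta(\beta,J)=\frac{(1-1/J)^2}{16\,b(\beta)}\,\big(1+o(1)\big).
\end{equation}
The inequality $b(\beta)>2b(\beta^2)$ is equivalent to $(2\beta^2-1)(1-\beta^2)>0$. In the stated range we therefore have $\frac12\Delta(\beta^2,J)>\Delta(\beta,J)$ for $J$ close to $1$, and Eq.~(\ref{two}) proves the theorem. \qed

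\section{Conclusions}

The free energy equivalence, proved in Ref.~\cite{OO} on the Nishimori line, holds at every temperature, every non-negative bias and every uniform field. It requires neither positivity of the Fourier modes nor any regularity of the potential, and the condition $\tau(K)\to0$ is necessary and sufficient. In a field, the equivalence extends to the local magnetization.

The bias is controlled by the two-point inequality (\ref{paireq}), which treats the mean and the variance of each bond together. Theorem \ref{counter} shows that they cannot be treated separately. The proof uses neither the detailed structure of the Parisi measure nor the location of the de Almeida-Thouless line.

We have not obtained a useful rate of convergence, because the constants in Lemma \ref{sampling} grow rapidly with the block size. It also remains to determine which pairs of distinct kernels give the mean-field value. Finally, Lemma \ref{concave} holds for any finite spin space, whereas Lemmas \ref{mono} and \ref{pair} use the Ising terminal condition. An extension to vector or quantum spins along these lines would require a counterpart of the two-point inequality in which the self-overlap also varies.

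\end{document}
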